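\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sing}{sing}
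\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\title{Compactness and regularity for Fueter sections\\ of monopole bundles of arbitrary charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove compactness and regularity theorems for Fueter sections of the bundle of centred $SU(2)$ monopoles of any charge $k$ over a closed oriented 3- or 4-manifold. If the $L^2$-norms of a sequence diverge, a rescaled subsequence converges in $W^{1,2}$ to a non-zero $k$-valued harmonic 1-form (resp.\ self-dual 2-form), however the monopoles cluster. If they are bounded, a subsequence converges to a Fueter section, smoothly away from its singular set. The singular set of any $W^{1,2}$ Fueter section is finite in dimension three and has Hausdorff dimension at most one in dimension four. Both bounds are optimal.
\end{abstract}

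\tableofcontents

\section{Introduction}

The Fueter equation is a Dirac equation whose unknown takes values in a bundle of hyperk\"ahler manifolds. Throughout, $(M,g)$ is a closed connected oriented Riemannian manifold of dimension $n\in\{3,4\}$, and $(a,b,c)$ is a cyclic permutation of $(1,2,3)$. An oriented orthonormal frame $(e_\mu)$ of $M$ determines a frame $(\eta_a)$ of a rank three bundle $E$:
\[
E=T^*M,\quad \eta_a=e^a\quad(n=3);\qquad\quad E=\Lambda^+T^*M,\quad \eta_a=e^0\wedge e^a+e^b\wedge e^c\quad(n=4).
\]
We declare these frames oriented and orthonormal. They form an $SO(3)$-bundle $P$, which carries the Levi-Civita connection.

\begin{definition}
Let $X$ be a hyperk\"ahler manifold with an isometric $SO(3)$-action that rotates its complex structures $I_1,I_2,I_3$. For a section $u$ of $P\times_{SO(3)}X$, put
\[
\F u=\sum_a I_a\nabla_au\quad(n=3),\qquad\quad \F u=\nabla_0u-\sum_aI_a\nabla_au\quad(n=4).
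\]
The norm $|\F u|$ does not depend on the frame. A \emph{Fueter section} is a section of class $W^{1,2}$ with $\F u=0$ almost everywhere.
\end{definition}

We take $X$ to be the moduli space $X_k$ of centred $SU(2)$ monopoles of charge $k\ge2$ on $\R^3$ \cite{AH}, and write $\X_k=P\times_{SO(3)}X_k$. Sections of this bundle arise in several ways.
\begin{itemize}
\item Donaldson and Segal \cite{DS} proposed that counts of Calabi--Yau and $G_2$ monopoles equal weighted counts of special Lagrangian and coassociative submanifolds. The weight of a submanifold of multiplicity $k$ should count Fueter sections of a charge $k$ monopole bundle over it. All charges, and both values of $n$, are needed.
\item Li \cite{Li} recently showed that, under suitable hypotheses, large mass monopoles concentrating along a smooth calibrated submanifold produce either a Fueter section or a multivalued harmonic form. The Fueter section is obtained in the class $W^{1,2}$.
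\item Following Taubes \cite{Ta} and Hohloch--Noetzel--Salamon \cite{HNS}, Esfahani \cite{Es} proposed 3-manifold invariants and Floer groups built from Fueter sections of $\X_k$.
\end{itemize}
Each of these calls for a compactness theorem. Walpuski's theorem \cite{Wa} assumes compact fibres and bounded energy, and neither is available here.

\subsubsection*{Fueter sections of monopole bundles}

Consider first smooth Fueter sections over a 3-manifold. If a sequence stays in a compact subset of $\X_k$, Esfahani \cite{Es} proved that a subsequence converges smoothly outside a closed $\mathcal H^1$-null set, and everywhere when $k=2$. For $k=2$, Esfahani and Li \cite{EL} proved that a divergent sequence subconverges, after rescaling, to a $\Z_2$-harmonic 1-form. Their argument rests on the Gibbons--Hawking form of the end of $X_2$.

They asked what happens for $k\ge3$. The end of $X_k$ is then much more complicated, because a monopole can break into a hierarchy of clusters \cite{Bi2,KS}. They predicted a multivalued harmonic limit for sections in the region of $k$ well separated monopoles, and left the other regions open. We treat all regions at once.

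Let $\g=\mathfrak{su}(k)$ and $Y=(\g\otimes\R^3)/SU(k)$, with the quotient metric. The conjugacy classes of commuting triples in $Y$ form an isometric copy of the space $\A_k$ of unordered $k$-tuples $\sum_i\lb x_i\rb$ in $\R^3$ with sum zero. Evaluating Nahm matrices at the midpoint of their interval gives an $SO(3)$-equivariant Lipschitz map
\[
\pi:X_k\longrightarrow Y,
\]
whose image stays within bounded distance of $\A_k$ (Section \ref{sec:moduli}). It determines the spectral curve of the monopole, and replaces the Gibbons--Hawking projection of \cite{EL}. We write $|p|$ for the distance from $\pi(p)$ to the origin, and $\|u\|_{L^2}$ for the $L^2$-norm of $|u|$.

For a section $v$ of $E$, put $\cD v=(dv,d^*v)$ if $n=3$, and $\cD v=dv$ if $n=4$.

\begin{definition}
A \emph{$k$-valued harmonic form} is a section $\V=\sum_i\lb v_i\rb$ of $P\times_{SO(3)}\A_k$, of class $W^{1,2}$ in the sense of Almgren \cite{DLS1}, such that $\cD v_i=0$ almost everywhere for each $i$.
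\end{definition}

Such a form is H\"older continuous. Outside a closed set of codimension at least two, it is locally a sum of $k$ smooth harmonic forms (Proposition \ref{prop:harmreg}). For $k=2$ and $n=3$ it is a $\Z_2$-harmonic 1-form.

Let $\sing(u)$ be the complement of the largest open set on which $u$ is smooth. Our main results are the following.

\begin{theorem}[Compactness]\label{thm:compact}
Let $k\ge2$, let $g_j\to g$ smoothly, and let $u_j$ be a Fueter section of $\X_k$ for the metric $g_j$. Put $R_j=\|u_j\|_{L^2}$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item The $R_j$ are bounded, and $u_j$ converges strongly in $W^{1,2}$ to a Fueter section $u$ for $g$. The convergence is smooth on compact subsets of $M\setminus\sing(u)$.
\item $R_j\to\infty$, and $\pi(u_j)/R_j$ converges in $W^{1,2}$, and in $L^q$ for all $q<\infty$, to a $k$-valued harmonic form $\V$ with $\|\V\|_{L^2}=1$. Moreover
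\[
R_j^{-2}|\nabla u_j|^2\longrightarrow|\nabla\V|^2\quad\text{in }L^1(M).
\]
\end{enumerate}
\end{theorem}

For $Y$-valued sections, convergence in $W^{1,2}$ means convergence in $L^2$ together with convergence of the Dirichlet energies.

\begin{theorem}[Regularity]\label{thm:reg}
Let $u$ be a Fueter section of $\X_k$. If $n=3$, then $\sing(u)$ is finite, and its cardinality is bounded in terms of $k$, $(M,g)$ and an upper bound for $\|u\|_{L^2}$. If $n=4$, then $\sing(u)$ has Hausdorff dimension at most one.
\end{theorem}

The $W^{1,2}$ part of Theorem \ref{thm:compact} holds for approximate solutions, and this gives a coercive estimate.

\begin{corollary}\label{cor:coercive}
Suppose $(M,g)$ has no non-zero $k$-valued harmonic form. Then there is a constant $C$ such that, for all metrics near $g$ and all $W^{1,2}$ sections $u$ of $\X_k$,
\[
\|u\|_{L^2}+\|\nabla u\|_{L^2}\le C(1+\|\F u\|_{L^2}).
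\]
In particular, the space of Fueter sections is compact in $W^{1,2}$.
\end{corollary}

The hypothesis holds if $\mathrm{Ric}>0$ ($n=3$), or if $\frac13\mathrm{Scal}-2W^+>0$ ($n=4$). For $n=3$, the estimate also bounds the energy of a Floer trajectory $\partial_tu=\F u$ on each slab $[t,t+1]\times M$ in terms of $\iint|\partial_tu|^2$.

\begin{remark}
Theorem \ref{thm:reg} is optimal for every $k$ (Example \ref{ex:sphere}). It applies in particular to the centred part of the $W^{1,2}$ sections obtained in \cite[Thm.~1.3, Rem.~1.4]{Li}. Neither theorem assumes that the sections stay in a compact subset of $\X_k$. Case (2) of Theorem \ref{thm:compact} occurs for every $k$, including limits whose sheets coincide identically (Example \ref{ex:product}).
\end{remark}

\begin{remark}
The closest work besides \cite{Es,EL} is \cite{Li}, which proves a dichotomy of the same shape for large mass monopoles. The last step in our proof of case (2) compares an energy upper bound with the multivalued Weitzenb\"ock formula; this step also appears in \cite{Li}. That paper refers to a further work on Fueter sections, which we have not seen, and which may overlap with the $W^{1,2}$ statements of Theorem \ref{thm:compact}.
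\end{remark}

\subsubsection*{Plan of the paper}

In \textbf{Section \ref{sec:moduli}} we prove estimates for Nahm data that are uniform over $X_k$. They come from a sharp differential inequality for $|T|^2$, and take the place of any asymptotic description of the metric. We deduce that $X_k$ has bounded geometry, and derive an exact Weitzenb\"ock formula. \textbf{Section \ref{sec:examples}} contains the examples.

In \textbf{Section \ref{sec:estimates}} we prove Theorem \ref{thm:reg}. The K\"ahler forms of $X_k$ are exact, but their primitives are large at infinity, so the obvious Caccioppoli inequality degenerates there. We recover a uniform inequality by studying the symplectic area of a disc as a function of its centre.

\textbf{Section \ref{sec:convergence}} proves Theorem \ref{thm:compact} and Corollary \ref{cor:coercive}. \textbf{Section \ref{sec:open}} lists what remains open.

\section{The monopole moduli space}\label{sec:moduli}

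Until Section \ref{sec:energy}, constants depend only on $k$ unless indicated otherwise.

\subsection{Nahm's equations}

By the work of Hitchin, Donaldson and Nakajima \cite{Hi,Do,Na}, $X_k$ is isometric, up to scale and compatibly with rotations, to the following hyperk\"ahler quotient.

Give $\g$ the inner product $\langle A,B\rangle=-\tr AB$, and use the Frobenius norm on all matrices. Fix an irreducible triple $\rho=(\rho_1,\rho_2,\rho_3)$ in $\g$ with $[\rho_a,\rho_b]=\rho_c$, and put
\[
\kappa=|\rho|^2=(k^3-k)/4 .
\]
Consider solutions $T=(T_0,\dots,T_3):(0,1)\to\g^4$ of
\begin{equation}\label{eq:nahm}
\dot T_a+[T_0,T_a]+[T_b,T_c]=0
\end{equation}
such that $T_0$ and $T_a-\rho_a/s-\rho_a/(s-1)$ extend continuously to $[0,1]$. Gauge transformations are maps $\sigma:[0,1]\to SU(k)$ with central values at both ends. They act by
\[
\sigma\cdot T=T-(d_T\sigma)\sigma^{-1},\qquad d_T\sigma=(\dot\sigma+[T_0,\sigma],[T_1,\sigma],[T_2,\sigma],[T_3,\sigma]).
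\]
The quotient is $X_k$, a complete connected hyperk\"ahler manifold. Its tangent space consists of the \emph{horizontal} vectors. These are the solutions $t$ of the linearised equations that are $L^2$-orthogonal to $d_T\lambda$ whenever $\lambda(0)=\lambda(1)=0$. The metric is the $L^2$ metric, and $\omega_a=\langle I_a\cdot,\cdot\rangle$ is given by
\[
\omega_a(t,t')=\int_0^1\big(\langle t_0,t_a'\rangle-\langle t_a,t_0'\rangle+\langle t_b,t_c'\rangle-\langle t_c,t_b'\rangle\big)\,ds .
\]
Write $\omega_a^J$ for this integral over a subinterval $J$. If $t$ solves the linearised equations, then for any $\lambda$ an integration by parts gives
\begin{equation}\label{eq:moment}
\omega_a^J(d_T\lambda,t)=\big[\langle\lambda,t_a\rangle\big]_{\partial J}.
\end{equation}
In particular, $\omega_a$ can be evaluated on any representatives of tangent vectors.

We usually work in a gauge with $T_0=0$, and then write $T=(T_1,T_2,T_3)$. The residue at $s=0$ is $\rho$, and the residue at $s=1$ is a conjugate $\rho'$ of $\rho$. A rotation acts by rotating the triple $T$ and restoring the residues by conjugation. The generator $K_\xi$ of the rotation $y\mapsto\xi\times y$ is thus represented by
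\begin{equation}\label{eq:K}
(0,\xi\times T)+d_T\lambda,\qquad\lambda=-\xi\cdot\rho\ \text{ near }0,\qquad\lambda=-\xi\cdot\rho'\ \text{ near }1.
\end{equation}
We abbreviate $K_{e_a}$ to $K_a$.

The remainder $w=T-\rho/s$ satisfies $\dot w=-\mathsf Sw/s+O(|w|^2)$, where $\mathsf S=\sum_a\ad\rho_a\otimes(e_a\times\cdot)$. Under $\rho$, the algebra $\g$ splits into representations of spin $m=1,\dots,k-1$. On the spin $m$ summand, the symmetric operator $\mathsf S$ has eigenvalues $-m,1,m+1$. These are non-zero integers, so variation of constants gives first $|w|=O(s|\log s|)$, and then
\begin{equation}\label{eq:pole}
|w|\le C's,\qquad|\dot w|\le C'\qquad\text{on }(0,\tfrac14].
\end{equation}
Here $C'$ depends only on $k$ and $\sup_{(0,1/4]}|w|$. The same holds at $s=1$.

\subsection{Uniform estimates on Nahm data}

For $p=[T]\in X_k$, put $|p|=|T(\frac12)|$. For $a,a'\in\{1,2,3\}$, define
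\[
Q_{aa'}(p)=\lim_{\epsilon\to0}\Big(\int_\epsilon^{1-\epsilon}\langle T_a,T_{a'}\rangle\,ds-\frac{2\kappa}{3\epsilon}\delta_{aa'}\Big).
\]
The limit exists by \eqref{eq:pole}.

\begin{proposition}\label{prop:nahm}
In the gauge $T_0=0$, the following hold for every $p\in X_k$.
\begin{enumerate}
\item $\int_J|\dot T|^2\le C_J$ for each compact interval $J\subset(0,1)$.
\item $|T-\rho/s|\le C(1+|p|)$ on $(0,\frac12]$, and $|T-\rho'/(s-1)|\le C(1+|p|)$ on $[\frac12,1)$.
\item $|Q_{aa'}(p)-\langle T_a(\frac12),T_{a'}(\frac12)\rangle|\le C(1+|p|)$.
\item $T(\frac12)$ is within distance $C$ of a commuting triple.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $h=|T|^2$ and $f=\langle T_1,[T_2,T_3]\rangle$. Equation \eqref{eq:nahm} gives
\begin{equation}\label{eq:h}
\frac d{ds}\langle T_a,T_{a'}\rangle=-2f\delta_{aa'},\qquad\ddot h=6|\dot T|^2 .
\end{equation}
The matrix $Z_a=T_b+\ii T_c$ satisfies $\dot Z_a=-\ii[T_a,Z_a]$, so its eigenvalues are constant. Also
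\[
|Z_a|^2=|T_b|^2+|T_c|^2,\qquad|[Z_a,Z_a^*]|=2|\dot T_a| .
\]

We use Henrici's inequality \cite{He}. For a $k\times k$ matrix $Z$ with eigenvalues $z_i$, it states that
\[
0\le|Z|^2-\sum_i|z_i|^2\le\sqrt{\kappa/3}\;|[Z,Z^*]| .
\]
Indeed, take $Z$ upper triangular and $H=\diag(\frac{k-1}2,\frac{k-3}2,\dots,\frac{1-k}2)$. Then $|H|^2=\kappa/3$ and $\tr(H[Z,Z^*])=\sum_{i<l}(l-i)|Z_{il}|^2$.

Let $2\ell$ be the sum of the squared moduli of all eigenvalues of $Z_1,Z_2,Z_3$. This is a constant. Summing Henrici's inequality over $a$ gives $0\le h-\ell\le\sqrt\kappa\,|\dot T|$, and hence
\begin{equation}\label{eq:KO}
(h-\ell)''\ge\frac6\kappa(h-\ell)^2 .
\end{equation}
The function $\kappa(s-\epsilon)^{-2}+\kappa(1-\epsilon-s)^{-2}$ satisfies the opposite inequality on $(\epsilon,1-\epsilon)$ and is infinite at the endpoints. By the maximum principle it dominates $h-\ell$. Letting $\epsilon\to0$,
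\begin{equation}\label{eq:upper}
\ell\le h\le\ell+\frac\kappa{s^2}+\frac\kappa{(1-s)^2}.
\end{equation}
In particular $\ell\le|p|^2\le\ell+8\kappa$.

Next let $\psi=s^3h-\kappa s$. By \eqref{eq:h},
\begin{equation}\label{eq:psi}
\ddot\psi=6s\,\Big|\frac d{ds}(sT)\Big|^2\ge0 .
\end{equation}
By \eqref{eq:pole}, $\psi$ and $\dot\psi$ tend to zero as $s\to0$. So $\psi\ge0$, that is, $h\ge\kappa/s^2$. In the same way $h\ge\kappa/(1-s)^2$.

(1) For a cutoff function $\chi$ compactly supported in $(0,1)$, we have $6\int\chi|\dot T|^2=\int\ddot\chi\,(h-\ell)$. This is bounded by \eqref{eq:upper}.

(2) On $[\frac14,\frac34]$ the claim follows from \eqref{eq:upper}. For $s\le\frac14$, convexity and \eqref{eq:upper} give
\[
\dot\psi(s)\le\psi(2s)/s\le8s^2(\ell+4\kappa).
\]
By \eqref{eq:psi} and Cauchy--Schwarz, the path $sT$ has length at most $Cs(1+|p|)$ over $[s/2,s]$. Summing over dyadic intervals gives $|sT-\rho|\le Cs(1+|p|)$. The other end is treated in the same way.

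(3) The trace-free part of $\langle T_a,T_{a'}\rangle$ is constant by \eqref{eq:h}, so only the trace matters. On $(0,\frac12]$ we have $\max(\ell,\kappa/s^2)\le h\le\ell+\kappa/s^2+4\kappa$. Therefore
\[
|h-\kappa/s^2-\ell|\le\min(\ell,\kappa/s^2)+4\kappa .
\]
The right side has integral at most $C(1+\sqrt\ell)$. Adding the other half of the interval gives $\tr Q=\ell+O(1+\sqrt\ell)$.

(4) By (1), there is $s_0\in[\frac14,\frac34]$ with $|[T_b,T_c](s_0)|\le C$ for all $b,c$, and $|T(s_0)-T(\frac12)|\le C$. It remains to show that an $m$-tuple of skew-Hermitian matrices $A_l$ with bounded commutators is at bounded distance from a commuting tuple; cf.\ \cite{PS}.

We induct on $m$. Cut the spectrum of $A_1$ at all gaps larger than one, and decompose the matrices into the corresponding blocks. The off-diagonal blocks of each $A_l$ are bounded, since $[A_1,A_l]$ is bounded. The block-diagonal part of $[A_l,A_{l'}]$ differs from the commutator of the block-diagonal parts by products of off-diagonal blocks. So the block-diagonal parts again have bounded commutators. Replace $A_1$ by a scalar on each block, which changes it by a bounded amount, and apply the inductive hypothesis to $A_2,\dots,A_m$ in each block. Finally, subtract the traces.
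\end{proof}

\begin{lemma}\label{lem:tangent}
Let $t$ be horizontal and let $J\subset(0,1)$ be a compact interval. In the gauge $T_0=0$,
\[
\sup_J|t|^2+\int_J|\dot t|^2\le C_J\|t\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Regard $T$ as an $\R^3$-invariant anti-self-dual connection on $(0,1)\times\R^3$. Its curvature is bounded by $C|\dot T|$, and $t$ is a 1-form with $d_T^+t=0$ and $d_T^*t=0$. The Bochner formula gives
\[
\tfrac12(|t|^2)''\ge|\dot t|^2-C|\dot T||t|^2 .
\]
Multiply by $\chi^2$, where $\chi$ is a cutoff equal to one on $J$, and integrate. Using Proposition \ref{prop:nahm}(1),
\[
\|(\chi t)'\|_{L^2}^2\le C_J\|t\|_{L^2}^2+C_J\sup|\chi t|\,\|t\|_{L^2}.
\]
Since $\sup|\chi t|\le\|(\chi t)'\|_{L^2}$, the lemma follows.
\end{proof}

\subsection{The projection and the rotation fields}

We embed $\A_k$ in $Y$ by sending $\sum\lb x_i\rb$ to the triple $x$ with components $\ii\diag(x_{1,a},\dots,x_{k,a})$. For unitary $\sigma$,
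\[
|x-\sigma x'\sigma^{-1}|^2=\sum_{i,l}|\sigma_{il}|^2|x_i-x'_l|^2 .
\]
The matrix $(|\sigma_{il}|^2)$ is doubly stochastic, so by Birkhoff's theorem the minimum is attained at a permutation. The embedding is therefore isometric for Almgren's metric on $\A_k$.

Define $SO(3)$-equivariant maps $\pi_s:X_k\to Y$ by $\pi_s(p)=[T(s)]$, and put $\pi=\pi_{1/2}$. Infinitesimal gauge transformations move $T(s)$ along its orbit. Hence, along a curve in $X_k$ with horizontal velocity $t$,
\begin{equation}\label{eq:speed}
\text{the speed of }\pi_s\text{ is at most }|\vec t(s)|,\qquad\vec t=(t_1,t_2,t_3).
\end{equation}

\begin{proposition}\label{prop:pi}
\begin{enumerate}
\item The map $\pi$ is Lipschitz, $d(\pi(p),\A_k)\le C$, and $d(\pi_s(p),\pi(p))\le C_s$.
\item The function $|p|$ is proper on $X_k$, and $|K_a|\le C(1+|p|)$.
\item $\omega_a(K_\xi,K_{\xi'})=\sum_{a'}(\xi\times\xi')_{a'}Q_{aa'}$.
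\end{enumerate}
\end{proposition}

\begin{proof}
(1) This follows from \eqref{eq:speed}, Lemma \ref{lem:tangent}, and parts (1) and (4) of Proposition \ref{prop:nahm}.

(2) Suppose $|p_j|$ is bounded. By Proposition \ref{prop:nahm}(2) and \eqref{eq:pole}, the Nahm data minus their polar parts are bounded in $C^1[0,1]$. Along a subsequence these remainders converge uniformly, and so do the conjugations taking $\rho$ to $\rho'$. Hence $p_j$ subconverges.

In \eqref{eq:K}, take $\lambda$ constant on $(0,\frac14]$ and on $[\frac34,1)$, with bounded derivative in between. The poles cancel, so this representative is bounded pointwise by $C(1+|p|)$.

(3) Let $t,t'$ be the representatives \eqref{eq:K} for $\xi,\xi'$, and let $J=[\epsilon,1-\epsilon]$. The vector $(0,\xi\times T)$ solves the linearised equations, so \eqref{eq:moment} gives
\[
\omega_a^J(t,t')=\omega_a^J\big((0,\xi\times T),(0,\xi'\times T)\big)+\big[\langle\lambda,t_a'\rangle\big]_{\partial J}-\big[\langle\lambda',(\xi\times T)_a\rangle\big]_{\partial J}.
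\]
In $\R^3$ we have $(\xi\times y)\times(\xi'\times y)=((\xi\times\xi')\cdot y)\,y$. So the first term on the right equals $\sum_{a'}(\xi\times\xi')_{a'}\int_J\langle T_a,T_{a'}\rangle$. By \eqref{eq:pole}, the second term is $O(\epsilon)$, and the third contributes $-\frac{2\kappa}{3\epsilon}(\xi\times\xi')_a+O(\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

Since $L_{K_c}\omega_b=\omega_a=-L_{K_b}\omega_c$, the forms
\[
\alpha_a=\tfrac12(\iota_{K_c}\omega_b-\iota_{K_b}\omega_c)
\]
are an equivariant triple of primitives for the $\omega_a$, as in \cite{EL}. Proposition \ref{prop:pi} gives
\begin{equation}\label{eq:alpha}
|\alpha_a|\le C(1+|p|),\qquad\alpha_a(K_l)=\tfrac12\big(\tr Q\,\delta_{al}-Q_{al}\big).
\end{equation}

\subsection{Bounded geometry}

\begin{proposition}\label{prop:bounded}
The manifold $X_k$ has bounded curvature, and its injectivity radius is bounded below by a positive constant.
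\end{proposition}

\begin{proof}
The curvature bound is a theorem of Bielawski \cite{Bi1}. By Klingenberg's lemma, it remains to exclude short geodesic loops. We use his observation that $\sup|\lambda|\le\|d_T\lambda\|_{L^2}$ when $\lambda(0)=0$.

Let $T^\tau$, $0\le\tau\le l$, be the horizontal lift of a unit speed geodesic loop. It is a geodesic in the space of solutions of \eqref{eq:nahm}. Its acceleration $N$ in the ambient affine space is therefore an orthogonal sum $\sum_aI_ad_T\lambda_a$, with each $\lambda_a$ vanishing at both ends. Differentiating \eqref{eq:nahm} twice in $\tau$ shows that the linearised Nahm operator sends $N$ to an expression quadratic in the velocity. Its $L^1$-norm is at most $C$. Integrating by parts as in \eqref{eq:moment},
\[
\|N\|_{L^2}^2=\sum_a\omega_a(d_T\lambda_a,N)\le C\sum_a\sup|\lambda_a|\le C\|N\|_{L^2}.
\]
Thus $T^l-T^0=lt+O(l^2)$ in $L^2$, where $t$ is a unit horizontal vector at $T=T^0$.

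On the other hand, $T^l=\sigma\cdot T$, and we may assume $\sigma(0)=1$. Then
\[
\sup|\sigma-1|\le\|d_T\sigma\|_{L^2}=\|T^l-T^0\|_{L^2}\le l .
\]
If $l$ is small, it follows that $\sigma(1)=1$ and $\sigma=e^\lambda$, where $\lambda$ vanishes at both ends and $\sup|\lambda|\le Cl$. Since
\[
(d_T\sigma)\sigma^{-1}=\frac{e^{\ad\lambda}-1}{\ad\lambda}\,d_T\lambda ,
\]
we get $T^l-T^0=-d_T\lambda+O(l^2)$. Pairing with $t$ gives $l\le Cl^2$.
\end{proof}

Consequently there is $\delta>0$ with the following properties, for every $p\in X_k$. Normal coordinates on $B_\delta(p)$ are 2-bi-Lipschitz, and in them $|I_a-I_a(p)|\le Cd(\cdot,p)$. The radial primitive $\alpha_a^p$ of $\omega_a$ on $B_\delta(p)$ satisfies $|\alpha_a^p|\le Cd(\cdot,p)$. Since $\alpha_a-\alpha^p_a$ is exact on $B_\delta(p)$,
\begin{equation}\label{eq:isop}
\Big|\int_\gamma\alpha_a\Big|\le C\,\mathrm{length}(\gamma)^2\qquad\text{for every loop $\gamma$ of length less than }\delta .
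\end{equation}
We fix cutoffs $\chi_p$, supported in $B_\delta(p)$ and equal to one on $B_{\delta/2}(p)$, with $|d\chi_p|\le C$.

\subsection{Sobolev sections and the energy formula}\label{sec:energy}

Embed $X_k$ isometrically as a closed submanifold of a Euclidean space \cite{Mu}. A section of $\X_k$ is of class $W^{1,2}$ if it is so in local trivialisations. In a trivialisation with connection form $A$,
\begin{equation}\label{eq:triv}
\nabla u=du+\sum_lA^lK_l(u),\qquad|\nabla u-du|\le C|A|(1+|u|).
\end{equation}
Also $|d|u||\le C|\nabla u|$, because $|p|$ is Lipschitz and rotation invariant.

\begin{lemma}\label{lem:stokes}
Let $\beta$ be a smooth 1-form on $X_k$ such that $|\beta|/(1+|p|)$ and $|d\beta|$ are bounded. For any $W^{1,2}$ map $w$ from an open set of $\R^n$ to $X_k$, we have $d(w^*\beta)=w^*d\beta$ as distributions.
\end{lemma}

\begin{proof}
If $\beta$ has compact support, extend it to the ambient space and mollify $w$. In general, apply this to $\chi(|p|/N)\beta$ for a standard cutoff $\chi$. These forms have compact support and uniformly bounded exterior derivatives, so we may let $N\to\infty$ by dominated convergence.
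\end{proof}

Let $\cR$ be the symmetric endomorphism of $E$ given by $\mathrm{Ric}$ if $n=3$, and by $\frac13\mathrm{Scal}-2W^+$ if $n=4$. The next result refines the energy formula of \cite{EL}. Weitzenb\"ock formulas for rotating actions go back to Pidstrygach \cite{Pi}; what we need is that the curvature term involves precisely $Q$.

\begin{proposition}[Energy formula]\label{prop:weitz}
Let $u$ be a $W^{1,2}$ section of $\X_k$, and let $\V=\sum\lb v_i\rb$ be a $W^{1,2}$ section of $P\times_{SO(3)}\A_k$. Then
\begin{align}
\int_M|\F u|^2&=\int_M|\nabla u|^2+\langle\cR,Q(u)\rangle,\label{eq:W1}\\
\int_M\sum_i|\cD v_i|^2&=\int_M\sum_i\big(|\nabla v_i|^2+\cR(v_i,v_i)\big).\label{eq:W2}
\end{align}
\end{proposition}

\begin{proof}
Expanding the square gives
\begin{equation}\label{eq:pointwise}
|\F u|^2\vol=|\nabla u|^2\vol+2\sum_a\omega_a(\nabla u,\nabla u)\wedge\eta_a ,
\end{equation}
where $\omega_a(\nabla u,\nabla u)$ denotes the pull-back of $\omega_a$ by $\nabla u$. The $(n-1)$-form $\Xi=\sum_a\alpha_a(\nabla u)\wedge\eta_a$ is globally defined. Let $F^l$ be the components of the curvature of $P$. For smooth $u$, a computation in a synchronous frame gives
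\[
d\Xi=\sum_a\omega_a(\nabla u,\nabla u)\wedge\eta_a+\sum_{a,l}\alpha_a(K_l)(u)\,F^l\wedge\eta_a .
\]
This persists for $W^{1,2}$ sections, by \eqref{eq:triv}, Lemma \ref{lem:stokes} and the chain rule. The chain rule applies because Cartan's formula bounds the differential of $\alpha_a(K_l)$ by $C(1+|p|)$. Integrating and using \eqref{eq:alpha}, we get \eqref{eq:W1} with $\cR$ replaced by the symmetric endomorphism $\cR'$ defined by
\[
\cR'(y,y)\,\vol=-\sum_{a,l}(|y|^2\delta_{al}-y_ay_l)\,F^l\wedge\eta_a .
\]

Now repeat the computation with $X_k$ replaced by $\R^3$, taking $\omega_a=dy_b\wedge dy_c$ and $\alpha_a=\frac12(y\times dy)_a$. Then \eqref{eq:pointwise} holds with $\cD$ in place of $\F$, and the second formula in \eqref{eq:alpha} holds with $Q=y\otimes y$. So for smooth sections $v$ of $E$,
\[
\int|\cD v|^2=\int|\nabla v|^2+\cR'(v,v).
\]
Comparison with the classical Weitzenb\"ock formula shows $\cR'=\cR$.

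In this case $\Xi$ is the pull-back of a smooth form on the total space of $E$. To prove \eqref{eq:W2}, it suffices to show $\int\sum_iv_i^*d(\varphi\Xi)=0$ for $\varphi$ supported in a coordinate ball of $M$. For Lipschitz $\V$, this holds because the graph is a current without boundary in the interior \cite[Thm.~2.1]{DLS2}. In general, $\V$ agrees with a $C\lambda$-Lipschitz map outside a set of measure $o(\lambda^{-2})$ \cite[Prop.~4.4]{DLS1}. The integrand is quadratic in the sheets and their derivatives, so we may let $\lambda\to\infty$.
\end{proof}

Since $|Q|\le C(1+|p|^2)$, formula \eqref{eq:W1} gives
\begin{equation}\label{eq:energy}
\|\nabla u\|_{L^2}\le\|\F u\|_{L^2}+C(1+\|u\|_{L^2}).
\end{equation}

\section{Examples of Fueter sections}\label{sec:examples}

These examples are not used in the proofs. By Donaldson's theorem \cite{Do}, $(X_k,I_3)$ is the space of based rational maps of degree $k$ whose poles sum to zero, modulo multiplication by non-zero constants. The denominator is $q(z)=\det(z+\ii Z_3)$. Rotations about $e_3$ rotate the variable $z$, and the reflection $y_3\mapsto-y_3$ inverts the numerator modulo $q$ \cite{HMM}. Hence the classes $[1/q]$ form a rotation invariant complex submanifold, which the reflection fixes pointwise.

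\begin{example}[Point singularities]\label{ex:sphere}
The axially symmetric monopole $p_0=[1/z^k]$ is an isolated fixed point of the rotations about $e_3$. The vector field $\sum I_aK_a$ is $SO(3)$-invariant, so it vanishes at $p_0$. Thus at $p_0$ we have $K_3=0$ and $I_1K_1+I_2K_2=0$. Moreover $K_1\ne0$, since no monopole of charge $k\ge2$ is spherically symmetric.

On the round $S^3$, let $r$ be the distance from a pole. Let $u(x)$ be the axially symmetric monopole with axis $e_3=\partial_r$. Then
\[
\nabla_1u=\cot r\,K_2,\qquad\nabla_2u=-\cot r\,K_1,\qquad\nabla_3u=0 .
\]
It follows that $\F u=-\cot r\,I_3(I_1K_1+I_2K_2)=0$. So $u$ is a $W^{1,2}$ Fueter section, singular exactly at the two poles. Its pull-back to $S^1\times S^3$ is singular along two circles.
\end{example}

\begin{example}[Spectral covers]\label{ex:product}
This extends the charge two examples of \cite{EL}. Let $M=\Sigma\times S^1$, where $\Sigma$ is a Riemann surface of genus at least two. Let
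\[
q=z^k+q_2z^{k-2}+\dots+q_k,\qquad q_m\in H^0(\Sigma,K_\Sigma^m),
\]
be a non-zero point of the Hitchin base. Its roots $\lambda_i$ define the $k$-valued harmonic form $\V_q=\sum\lb\mathrm{Re}\,\lambda_i\rb$. Write the $q_m$ in a unitary coframe, and let $\bar q$ be the polynomial with conjugate coefficients. Then $u_q=[1/\bar q]$ is an $S^1$-invariant section, anti-holomorphic for $I_3$. It is therefore a smooth Fueter section.

Suppose the discriminant of $q$ is not identically zero, and let $q^t$ have roots $t\lambda_i$. Fix a point of $M$ where the roots are distinct, and choose $\sum\lb x_i\rb\in\A_k$ within distance $C$ of $\pi(u_{q^t})$. The eigenvalues of a normal matrix move by a bounded amount under a bounded perturbation. So the components of the $x_i$ along $\Sigma$ are $t\,\mathrm{Re}\,\lambda_i+O(1)$, and they are far apart for large $t$. By reflection symmetry, $\sum\lb x_i\rb$ is within bounded distance of its mirror image. This forces the components along $S^1$ to be bounded.

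Hence $\pi(u_{q^t})/t\to\V_q$ almost everywhere, and Theorem \ref{thm:compact} upgrades this to convergence in $W^{1,2}$. Such $q$ are dense in the Hitchin base. By a diagonal argument, every $\V_q/\|\V_q\|_{L^2}$ occurs in case (2) of Theorem \ref{thm:compact}, even when $q$ has repeated factors.
\end{example}

\section{A priori estimates on Fueter sections}\label{sec:estimates}

Let $u$ be a Fueter section with $\|u\|_{L^2}\le\Lambda$, where $\Lambda\ge1$. By \eqref{eq:energy} and the Sobolev inequality,
\[
\|\nabla u\|_{L^2}+\|u\|_{L^4}\le C\Lambda .
\]
All constants below are uniform along a smoothly convergent sequence of metrics. We write $d_x$ for the distance from $x$, and $\nabla_r$ for the derivative along $\nabla d_x$. Put
\[
\cE(x,r)=r^{2-n}\int_{B(x,r)}|\nabla u|^2 .
\]

Near $x$, we use normal coordinates $y$ and a radially parallel frame. Then $u$ is a map $B_{r_0}\to X_k$, with $r_0$ independent of $x$. Let $\F_0$ be the Fueter operator of flat $\R^n$, and put $\Theta(r)=r^{2-n}\int_{B_r}|du|^2$. By \eqref{eq:triv},
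\[
|\nabla u-du|\le C|y|(1+|u|),\qquad|\F_0u|\le C|y|(1+|u|+|du|).
\]
Since $n\le4$, the $L^4$ bound gives $r^{2-n}\int_{B_r}(1+|u|)^2\le C\Lambda^2$. Therefore
\begin{equation}\label{eq:errors}
r^{2-n}\int_{B_r}|\nabla u-du|^2\le C\Lambda^2r^2,\qquad r^{2-n}\int_{B_r}|\F_0u|^2\le Cr^2(\Theta(r)+\Lambda^2).
\end{equation}

\subsection{Monotonicity}

For smooth sections with compact fibres, the following is in \cite{Wa}.

\begin{lemma}\label{lem:mono}
For all $x\in M$ and $r\le r_0$,
\[
\cE(x,r)\le C\Lambda^2,\qquad\int_{B(x,r_0)}d_x^{2-n}|\nabla_ru|^2\le C\Lambda^2 .
\]
Moreover $\|u\|_{L^q}\le C_q\Lambda$ for all $q<\infty$.
\end{lemma}

\begin{proof}
In this proof $\eta_a$ denotes the constant form on $\R^n$, so that $d(\iota_y\eta_a)=(n-2)\eta_a$. The forms $u^*\omega_a$ are closed by Lemma \ref{lem:stokes}. By \eqref{eq:pointwise} and Stokes' theorem, for almost every $r$,
\[
(n-2)\int_{B_r}\big(|du|^2-|\F_0u|^2\big)=-2\int_{\partial B_r}\sum_au^*\omega_a\wedge\iota_y\eta_a\le r\int_{\partial B_r}\big(|du|^2-|\partial_ru|^2\big).
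\]
To see the inequality, take a frame whose radial vector is $e_3$ if $n=3$, and $e_0$ if $n=4$. It then says that $|\sum I_a\partial_au|^2\ge0$, the sum being over the tangential directions. Together with \eqref{eq:errors}, this gives
\[
\Theta'(r)\ge r^{2-n}\int_{\partial B_r}|\partial_ru|^2-Cr(\Theta(r)+\Lambda^2).
\]
Integrating from $r$ to $r_0$ proves the first two estimates, since $\nabla_ru=\partial_ru$ in our frame. By the Poincar\'e inequality, $|u|$ then has BMO norm at most $C\Lambda$. The John--Nirenberg inequality gives the $L^q$ bounds.
\end{proof}

\subsection{A uniform reverse Poincar\'e inequality}

Let $w$ be a $W^{1,2}$ map from a ball in $\R^n$ to $X_k$, and let $\beta$ be as in Lemma \ref{lem:stokes}. Let $D_h$ be the disc of radius $h$ about the origin in an oriented 2-plane. Define the \emph{flux}
\[
\Phi(y)=\int_{y+D_h}w^*d\beta .
\]
Then $\Phi\in W^{1,1}$, and for almost every $y$,
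\begin{equation}\label{eq:flux}
\Phi(y)=\int_{y+\partial D_h}w^*\beta,\qquad|\nabla\Phi(y)|\le C\sup|d\beta|\int_{y+\partial D_h}|dw|^2 .
\end{equation}
Indeed, if $\zeta$ is a smooth 1-form, then $\int_{y+D_h}d\zeta=\int_{y+\partial D_h}\zeta$, and the derivative of this function in a direction $v$ is $\int_{y+\partial D_h}\iota_vd\zeta$. Apply this to mollifications of $\zeta=w^*\beta$, and use Lemma \ref{lem:stokes}.

The point of the next lemma is that its constants do not depend on $p$.

\begin{lemma}\label{lem:reverse}
For each $\theta>0$ there is $\epsilon>0$ with the following property. If $w\in W^{1,2}(B_1,X_k)$ and $p\in X_k$ satisfy $\int_{B_1}\big(|dw|^2+d(w,p)^2\big)\le\epsilon$, then
\[
\int_{B_{1/4}}|dw|^2\le\theta\int_{B_1}|dw|^2+C\int_{B_1}\big(d(w,p)^2+|\F_0w|^2\big).
\]
The constant $C$ depends only on $k$.
\end{lemma}

\begin{proof}
On $B_\delta(p)$ write $\alpha_a-\alpha_a^p=df_a$. Put
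\[
\gamma_a=\chi_p\alpha_a^p,\qquad\beta_a=\alpha_a-\gamma_a-d(\chi_pf_a).
\]
Then $\omega_a=d\gamma_a+d\beta_a$, and $\beta_a$ vanishes on $B_{\delta/2}(p)$. Also $|\gamma_a|\le Cd(\cdot,p)$ and $|d\gamma_a|+|d\beta_a|\le C$.

Let $\varphi$ be a cutoff supported in $B_{1/2}$ and equal to one on $B_{1/4}$. By \eqref{eq:pointwise},
\[
\int\varphi^2|dw|^2=\int\varphi^2|\F_0w|^2-2\sum_a\int\varphi^2\,w^*(d\gamma_a+d\beta_a)\wedge\eta_a .
\]
After integration by parts, the terms with $\gamma_a$ are bounded by
\[
C\int\varphi\,d(w,p)|dw|\le\frac12\int\varphi^2|dw|^2+C\int_{B_1}d(w,p)^2 .
\]

Each remaining term is the integral of $\varphi^2$ against the component of some $w^*d\beta_a$ along a coordinate plane. Let $\Phi$ be the corresponding flux, with $h<\frac14$. Averaging $\varphi^2$ over discs of radius $h$ changes it by $O(h)$. The term is therefore bounded by
\begin{equation}\label{eq:betaterm}
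Ch\int_{B_1}|dw|^2+Ch^{-2}\|\Phi\|_{L^1(B_{1/2})}.
\end{equation}

If the integral of $|dw|^2+d(w,p)^2$ over the circle $y+\partial D_h$ is less than a constant $c(h)>0$, then $w$ maps this circle into $B_{\delta/2}(p)$. In that case $\Phi(y)=0$ by \eqref{eq:flux}. By Fubini, the set $U=\{y\in B_{1/2}:\Phi(y)\ne0\}$ has measure at most $C(h)\epsilon$. For small $\epsilon$ this is less than half the ball. H\"older's inequality, the Sobolev--Poincar\'e inequality and \eqref{eq:flux} then give
\[
\|\Phi\|_{L^1(B_{1/2})}\le|U|^{1/n}\|\Phi\|_{L^{n/(n-1)}}\le C|U|^{1/n}\|\nabla\Phi\|_{L^1}\le C(h)\epsilon^{1/n}\int_{B_1}|dw|^2 .
\]
Choosing first $h$ and then $\epsilon$ small makes \eqref{eq:betaterm} an arbitrarily small multiple of $\int_{B_1}|dw|^2$.
\end{proof}

\subsection{Energy decay and local regularity}

We now follow the blow-up scheme used for energy minimising maps \cite{SU,Si}.

\begin{lemma}\label{lem:decay}
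There are $\epsilon_0>0$, $\tau\in(0,\frac18)$ and $C$, depending only on $k$, such that every $w\in W^{1,2}(B_1,X_k)$ with $\int_{B_1}|dw|^2\le\epsilon_0$ satisfies
\[
\tau^{2-n}\int_{B_\tau}|dw|^2\le\frac14\int_{B_1}|dw|^2+C\int_{B_1}|\F_0w|^2 .
\]
\end{lemma}

\begin{proof}
Fix $\tau$, and suppose no $\epsilon_0$ and $C$ work. Then there are maps $w_j$ with
\[
\epsilon_j=\|dw_j\|_{L^2}\to0,\qquad\|\F_0w_j\|_{L^2}=o(\epsilon_j),\qquad\tau^{2-n}\int_{B_\tau}|dw_j|^2\ge\tfrac14\epsilon_j^2 .
\]
By the Poincar\'e and Sobolev inequalities, there are points $p_j$ with $\|d(w_j,p_j)\|_{L^4}\le C\epsilon_j$. Define
\[
\tilde w_j=\epsilon_j^{-1}\chi_{p_j}(w_j)\exp_{p_j}^{-1}(w_j),
\]
with values in $T_{p_j}X_k\cong\mathbb H^{k-1}$. These maps are bounded in $W^{1,2}$. With respect to the constant complex structures on $\mathbb H^{k-1}$,
\[
|\F_0\tilde w_j|\le C\epsilon_j^{-1}\big(|\F_0w_j|+d(w_j,p_j)|dw_j|\big),
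\]
which tends to zero in $L^1$. So a subsequence converges in $L^2$ to a solution $\tilde w$ of the linear Fueter equation. This limit is harmonic, and hence $|\tilde w(y)-\tilde w(0)|\le C|y|$ on $B_{1/2}$.

Put $p_j'=\exp_{p_j}(\epsilon_j\tilde w(0))$. Where $d(w_j,p_j)<\delta/2$, we have $d(w_j,p_j')\le2\epsilon_j|\tilde w_j-\tilde w(0)|$. Elsewhere $d(w_j,p_j')^2\le Cd(w_j,p_j)^4$, which has integral $O(\epsilon_j^4)$. Thus
\[
\limsup_j\,\epsilon_j^{-2}\tau^{-n}\int_{B_{4\tau}}d(w_j,p_j')^2\le C\tau^2 .
\]
Apply Lemma \ref{lem:reverse} to $w_j(4\tau\,\cdot)$ and $p_j'$. Letting $j\to\infty$ and then $\theta\to0$ gives $\frac14\le C\tau^2$, with $C$ independent of $\tau$. This is false for small $\tau$.
\end{proof}

For the rest of this section, constants may also depend on $\Lambda$.

\begin{proposition}[Local regularity]\label{prop:eps}
There are $\epsilon_1,r_1>0$ such that, if $r\le r_1$ and $\cE(x,r)\le\epsilon_1$, then $u$ is smooth on $B(x,r/8)$. On this ball $|u|$ and all derivatives of $u$ are bounded by constants depending on $r$, but not on $u$.
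\end{proposition}

\begin{proof}
Let $x'\in B(x,r/2)$, and form $\Theta$ with centre $x'$. By \eqref{eq:errors}, $\Theta(r/2)\le C(\epsilon_1+r^2)$. As long as $\Theta(s)\le\epsilon_0$, Lemma \ref{lem:decay} and \eqref{eq:errors} give
\[
\Theta(\tau s)\le\tfrac14\Theta(s)+Cs^2 .
\]
For small $\epsilon_1$ and $r_1$ we can iterate indefinitely. This gives $\cE(x',s)\le C(s/r)^{2\gamma}$ for all $s\le r/2$, with a fixed $\gamma\in(0,1)$.

By Morrey's lemma, $|u|$ is H\"older continuous, hence bounded, on $B(x,r/4)$. As $|p|$ is proper, $u$ takes values there in a fixed compact set. By \eqref{eq:triv} and Morrey's lemma again, $u$ itself satisfies a H\"older estimate. In local coordinates on $X_k$, the Fueter equation is now a first order elliptic system with H\"older coefficients and right hand side. The $L^q$ and Schauder estimates give the result.
\end{proof}

\subsection{The singular set}

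\begin{lemma}\label{lem:symmetry}
There are $\epsilon_2,r_2>0$ with the following property. Let $r\le r_2$, and let $L$ be a linear subspace of codimension two in normal coordinates at $x$. If
\[
r^{2-n}\int_{B(x,r)}|\nabla_Lu|^2\le\epsilon_2,
\]
where $\nabla_L$ denotes the derivative in the directions of $L$, then $x\notin\sing(u)$.
\end{lemma}

\begin{proof}
Let $N$ be a large integer. By Lemma \ref{lem:mono}, there is $s=4^{-m}r$ with $1\le m\le N$ such that $w(y)=u(sy)$ satisfies $\int_{B_2\setminus B_{1/2}}|\partial_rw|^2\le C/N$. Choose first $N$ large, and then $\epsilon_2,r_2$ small. By \eqref{eq:errors}, this makes
\[
\nu=\int_{B_2}\big(|\F_0w|^2+|d_Lw|^2\big)+\int_{B_2\setminus B_{1/2}}|\partial_rw|^2
\]
as small as we wish.

Choose the frame so that $L^\perp$ is spanned by $e_1,e_2$, and put $G=|I_1\partial_1w+I_2\partial_2w|$. Then
\begin{equation}\label{eq:CR}
G\le|\F_0w|+C|d_Lw|,\qquad|\partial_1w|^2+|\partial_2w|^2=G^2-2\omega_3(\partial_1w,\partial_2w).
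\end{equation}
The quantity $G$ is unchanged by rotating $e_1,e_2$. So $|\partial_{v'}w|\le|\partial_vw|+G$ for any orthonormal pair $v,v'$ in $L^\perp$.

Let $\Omega$ be the set of $y\in B_2$ at distance at least $\frac12$ from $L$. At $y\in\Omega$, take $v$ along the projection of $y$ to $L^\perp$. Then $|\partial_vw|\le C(|\partial_rw|+|d_Lw|)$. It follows that
\[
\int_\Omega|dw|^2\le C\nu .
\]

Let $\Phi$ be the flux for $\beta=\alpha_3$ and the unit disc $D_1\subset L^\perp$. For $y\in B_{1/4}$, the circle $y+\partial D_1$ lies in $\Omega$. So \eqref{eq:flux} gives $\|\nabla\Phi\|_{L^1(B_{1/4})}\le C\nu$. For at least half of these $y$, the image of the circle has length at most $C\sqrt\nu$, and then $|\Phi(y)|\le C\nu$ by \eqref{eq:isop}. The Poincar\'e inequality now gives
\[
\|\Phi\|_{L^1(B_{1/4})}\le C\nu .
\]
Integrate the identity in \eqref{eq:CR} over $y+D_1$, and then over $y\in B_{1/4}$. This yields $\int_{B_{1/8}}|dw|^2\le C\nu$. Hence $\cE(x,s/8)\le\epsilon_1$, and Proposition \ref{prop:eps} applies.
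\end{proof}

The remaining step is a dimension reduction in the manner of Almgren; cf.\ \cite{Si}.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Write $S=\sing(u)$.

\emph{The case $n=3$.} Let $x\in M$ and $x'\in S$, with $r=d(x,x')$ positive and small. For $\sigma<\frac12$, the field $\nabla d_x$ on $B(x',\sigma r)$ is within $C\sigma$ of a constant unit vector. Let $L$ be the span of this vector. By Lemmas \ref{lem:symmetry} and \ref{lem:mono},
\[
\epsilon_2<(\sigma r)^{-1}\int_{B(x',\sigma r)}|\nabla_Lu|^2\le C\sigma^2+\frac C\sigma\int_{B(x,2r)\setminus B(x,r/2)}d_x^{-1}|\nabla_ru|^2 .
\]
Fixing $\sigma$ small, we get a definite lower bound for the last integral. By Lemma \ref{lem:mono}, there is therefore a constant $N$ such that, for every $x$, at most $N$ of the annuli $\{2^{-l-1}<d_x\le2^{-l}\}$ meet $S$.

Any subset of $M$ having this property at each of its points has at most $C_0^N$ elements, where $C_0$ depends only on $(M,g)$. For $N=0$ this is clear. In general, if the set has diameter $D>0$, cover it by $C_0$ subsets of diameter at most $D/8$. Every point of the set is at distance at least $D/3$ from some other point of the set. So each subset has the same property with $N-1$ in place of $N$, and the claim follows by induction.

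\emph{The case $n=4$.} Fix a small $\sigma>0$, and let $\epsilon>0$ be chosen below. By Lemma \ref{lem:mono}, $S$ is the union of the sets
\[
S_m=\Big\{x\in S:\int_{B(x,1/m)}d_x^{-2}|\nabla_ru|^2\le\epsilon\Big\}.
\]
Let $x\in S_m$, let $r\le1/(2m)$ be small, and use normal coordinates at $x$. If $x'\in S_m\cap B(x,r)$ has coordinates $y'$, then $\frac12\nabla d_{x'}^2=y-y'+O(r^3)$ on $B(x,r)$. Subtracting the fields centred at $x$ and at $x'$ gives
\[
r^{-2}\int_{B(x,r)}|\nabla_{y'/r}u|^2\le C(\epsilon+r^4).
\]

Suppose $S_m\cap B(x,r)$ is not contained in the $\sigma r$-neighbourhood of any line through $x$. Then it contains points $y',y''$ with $|y'|\ge\sigma r$ and $d(y'',\R y')\ge\sigma r$. Their span $L$ satisfies
\[
r^{-2}\int_{B(x,r)}|\nabla_Lu|^2\le C\sigma^{-4}(\epsilon+r^4).
\]
If $\epsilon$ and $r$ are small in terms of $\sigma$, this contradicts Lemma \ref{lem:symmetry}.

So for all small $r$, the set $S_m\cap B(x,r)$ is covered by $C/\sigma$ balls of radius $4\sigma r$ centred on $S_m$. Iterating, $S_m$ has Hausdorff dimension at most $\log(C/\sigma)/\log(1/(4\sigma))$. The same bound holds for $S$, and it tends to one as $\sigma\to0$.
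\end{proof}

\section{Convergence}\label{sec:convergence}

\subsection{Regularity of $k$-valued harmonic forms}

We use the following theorem of Stuvard \cite{St}. Let $\Sigma^n$ be a compact oriented minimal submanifold of a closed Riemannian manifold. Suppose a $k$-valued $W^{1,2}$ normal field minimises the second variation of area, summed over its sheets, among fields with the same boundary values. Then it is locally H\"older continuous. Outside a closed set of Hausdorff dimension at most $n-2$, it is locally a sum of classical Jacobi fields, any two of which are identical or disjoint.

\begin{proposition}\label{prop:harmreg}
A $k$-valued harmonic form is H\"older continuous. Outside a closed set of Hausdorff dimension at most $n-2$, it is locally a sum of $k$ smooth harmonic forms, any two of which are identical or disjoint.
\end{proposition}

\begin{proof}
Near the zero section of $E$, consider the metric
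\[
\big(1+\tfrac1n\cR(y,y)\big)g+|\nabla y|^2 ,
\]
and extend it to the fibrewise one-point compactification of $E$. The zero section is totally geodesic, with normal bundle $(E,\nabla)$. Its second variation of area is $\int|\nabla v|^2+\cR(v,v)$. The proof of \eqref{eq:W2} does not use that the sheets sum to zero. So this functional is non-negative on all $k$-valued sections of $E$, and it vanishes on a harmonic one. A $k$-valued harmonic form is therefore a minimiser, and Stuvard's theorem applies.
\end{proof}

\subsection{Bounded sequences}

In this subsection and the next, the metric is fixed and the $u_j$ are arbitrary $W^{1,2}$ sections of $\X_k$. We put $R_j=\|u_j\|_{L^2}$.

\begin{proposition}\label{prop:boundedcase}
If $R_j$ is bounded and $\|\F u_j\|_{L^2}\to0$, then a subsequence converges strongly in $W^{1,2}$ to a Fueter section.
\end{proposition}

\begin{proof}
By \eqref{eq:energy} and \eqref{eq:triv}, the derivatives $du_j$ are bounded in $L^2$ in local trivialisations. Since $|p|$ is proper, $u_j$ takes values in a fixed compact set on at least half of each coordinate ball. So $u_j$ is bounded in $W^{1,2}$.

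Pass to a subsequence converging weakly and almost everywhere to a section $u$, with $|u_j|\to|u|$ in $L^2$. By the growth bounds, $K_l(u_j)\to K_l(u)$ in $L^2$ and $Q(u_j)\to Q(u)$ in $L^1$. In particular $\nabla u_j\rightharpoonup\nabla u$. Applying \eqref{eq:W1} to $u_j$ and to $u$,
\[
\|\nabla u\|_{L^2}^2\le\lim_j\|\nabla u_j\|_{L^2}^2=-\int\langle\cR,Q(u)\rangle=\|\nabla u\|_{L^2}^2-\|\F u\|_{L^2}^2 .
\]
Hence $\F u=0$ and the norms converge, so the convergence is strong.
\end{proof}

\subsection{Divergent sequences}

Let $\Fr$ be the oriented orthonormal frame bundle of $M$, with fibres of total mass one, and let $H_\mu$ be its standard horizontal vector fields. We view sections of associated bundles as equivariant maps on $\Fr$. Fix a countable dense set $\{y_l\}$ in $Y$, and for $v:\Fr\to Y$ put
\[
|H_\mu v|=\sup_l|H_\mu\,d(v,y_l)| .
\]
This is the speed of $v$ along the flow of $H_\mu$. The Dirichlet energy of $v$ is $\|\nabla v\|_{L^2}^2=\int_\Fr\sum_\mu|H_\mu v|^2$. For $\A_k$-valued sections, the integrand is the usual $\sum_i|\nabla v_i|^2$ \cite[Prop.~2.17]{DLS1}.

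\begin{lemma}\label{lem:lsc}
Let $v_j$ be $Y$-valued sections, bounded in $L^2$, with $|H_\mu v_j|\le G_{j,\mu}$. Suppose $G_{j,\mu}\rightharpoonup G_\mu$ in $L^2(\Fr)$. Then a subsequence of $v_j$ converges in $L^2$ and almost everywhere to a $W^{1,2}$ section $v$ with $|H_\mu v|\le G_\mu$.
\end{lemma}

\begin{proof}
By equivariance, the vertical derivatives of $d(v_j,y_l)$ are bounded by $C|v_j|$. So these functions, and $|v_j|$, are bounded in $W^{1,2}(\Fr)$. Along a subsequence they all converge in $L^2$ and almost everywhere. Closed balls in $Y$ are compact, so $v_j$ converges almost everywhere, and then in $L^2$. The inequalities $\pm H_\mu d(v_j,y_l)\le G_{j,\mu}$ pass to the weak limit.
\end{proof}

\begin{proposition}\label{prop:divergent}
Suppose $R_j\to\infty$ and $\|\F u_j\|_{L^2}=o(R_j)$. Then a subsequence of $\pi(u_j)/R_j$ converges in $W^{1,2}$ to a $k$-valued harmonic form $\V$ with $\|\V\|_{L^2}=1$. Moreover $R_j^{-2}|\nabla u_j|^2\to|\nabla\V|^2$ in $L^1$.
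\end{proposition}

\begin{proof}
By \eqref{eq:energy}, $\|\nabla u_j\|_{L^2}\le CR_j$. At each point of $\Fr$, let $t$ be the horizontal vector representing $H_\mu u_j$, and define
\[
G_{j,\mu}(s)=R_j^{-1}|\vec t(s)|,\qquad0<s<1 .
\]
By \eqref{eq:speed}, the section $v_j^s=\pi_s(u_j)/R_j$ satisfies $|H_\mu v_j^s|\le G_{j,\mu}(s)$. The metric on $X_k$ is the $L^2$ metric over an interval of length one, so pointwise on $\Fr$,
\begin{equation}\label{eq:slices}
\sum_\mu\int_0^1G_{j,\mu}(s)^2\,ds\le R_j^{-2}|\nabla u_j|^2 .
\end{equation}
By Lemma \ref{lem:tangent}, the maps $s\mapsto G_{j,\mu}(s)\in L^2(\Fr)$ are uniformly bounded and uniformly H\"older continuous on compact subintervals. Pass to a subsequence such that $G_{j,\mu}(s)\rightharpoonup G_\mu(s)$ for every $s$. The weak convergence then also holds in $L^2(\Fr\times(0,1))$.

By Lemma \ref{lem:lsc}, we may assume $v_j^{1/2}\to\V$ in $L^2$. Then $\|\V\|_{L^2}=1$. By Proposition \ref{prop:pi}(1), $\V=\sum\lb v_i\rb$ takes values in $\A_k$, and $v_j^s\to\V$ in $L^2$ for \emph{every} $s$. Applying Lemma \ref{lem:lsc} for each $s$ gives
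\[
|H_\mu\V|\le G_\mu(s),\qquad0<s<1 .
\]

By Proposition \ref{prop:nahm}(3), $R_j^{-2}Q(u_j)\to\sum_iv_i\otimes v_i$ in $L^1$. We now combine \eqref{eq:slices} with the energy formulas \eqref{eq:W1} and \eqref{eq:W2}:
\begin{align*}
\|\nabla\V\|_{L^2}^2&\le\sum_\mu\int_0^1\|G_\mu(s)\|_{L^2}^2\,ds\le\lim_jR_j^{-2}\|\nabla u_j\|_{L^2}^2\\
&=-\int\sum_i\cR(v_i,v_i)=\|\nabla\V\|_{L^2}^2-\int\sum_i|\cD v_i|^2 .
\end{align*}
Hence $\V$ is harmonic, and every inequality is an equality.

It follows that $G_{j,\mu}\to|H_\mu\V|$ strongly in $L^2(\Fr\times(0,1))$, and that the difference between the two sides of \eqref{eq:slices} tends to zero in $L^1$. This proves the convergence of the energy densities. By equicontinuity in $s$, we also get $G_{j,\mu}(\frac12)\to|H_\mu\V|$ in $L^2(\Fr)$. So $\limsup\|\nabla v_j^{1/2}\|_{L^2}\le\|\nabla\V\|_{L^2}$. Lemma \ref{lem:lsc} gives the opposite inequality for the lower limit.
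\end{proof}

\subsection{Proofs of the main results}

For a metric $g'$ close to $g$, identify the two frame bundles by the positive symmetric endomorphism of $TM$ that takes $g$-orthonormal frames to $g'$-orthonormal frames. This identifies the monopole bundles. By \eqref{eq:triv}, as $g'\to g$,
\begin{equation}\label{eq:metrics}
|\nabla^{g'}u-\nabla^gu|\le o(1)(1+|u|),\qquad\big||\F_{g'}u|-|\F_gu|\big|\le o(1)(1+|u|+|\nabla u|).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
By \eqref{eq:energy} for $g_j$, and by \eqref{eq:metrics}, we have $\|\F_gu_j\|_{L^2}=o(1+R_j)$.

If $R_j\to\infty$, apply Proposition \ref{prop:divergent}. The convergence in $L^q$ follows by interpolation with the bounds of Lemma \ref{lem:mono}.

Otherwise, pass to a subsequence with $R_j$ bounded, and let $u$ be the limit given by Proposition \ref{prop:boundedcase}. If $x\notin\sing(u)$, then $u$ satisfies $\cE(x,r)<\epsilon_1$ for some $r\le r_1$. By strong convergence, so does $u_j$ for all large $j$. Proposition \ref{prop:eps} then gives smooth convergence near $x$.
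\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coercive}]
If the estimate failed for $g$, then by \eqref{eq:energy} there would be sections with $R_j\to\infty$ and $\|\F u_j\|_{L^2}=o(R_j)$. Proposition \ref{prop:divergent} would produce a non-zero $k$-valued harmonic form. For nearby metrics, the errors in \eqref{eq:metrics} can be absorbed into the left side. Compactness follows from Proposition \ref{prop:boundedcase}.
\end{proof}

\section{Open questions}\label{sec:open}

Two issues remain before one can count Fueter sections in every charge.

\begin{question}[Formation of singularities]
For $n=3$ and $k\ge3$, can a limit of smooth Fueter sections have a singular point? Can such a sequence be bounded in $L^2$ and unbounded in $L^\infty$?
\end{question}

For $k=2$ both answers are negative, by \cite{Es,EL}. Theorems \ref{thm:compact} and \ref{thm:reg} confine both phenomena to finitely many points, but do not exclude them.

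\begin{question}[Generic compactness \cite{EL}]
Is the space of Fueter sections over a 3-manifold compact for a generic metric?
\end{question}

Corollary \ref{cor:coercive} gives compactness in $W^{1,2}$ for the metrics without $k$-valued harmonic forms. These metrics are not dense in general: if $b_1(M)>0$, every metric carries such a form. A full answer will need an obstruction at lower order than the limit $\V$ found here.

\end{document}
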